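# The Kenig–Toro theorem in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study harmonic measure for the sub-Laplacian on Reifenberg flat domains with regular boundary, in an arbitrary Carnot group. The logarithm of the Poisson kernel has vanishing mean oscillation if and only if the squared vertical $\beta$-numbers of the boundary satisfy a vanishing Carleson condition. The two norms are comparable when either is small. In the Heisenberg groups $\mathbb H^n$, $n\ge 2$, both conditions are equivalent to the horizontal normal being in VMO. In $\mathbb H^1$, a small BMO norm of the normal does not control the Poisson kernel.

## 1. Introduction

Uniform rectifiability in Heisenberg groups was developed with the sub-Laplace equation in view. Orponen [O] showed that the boundedness of horizontally antisymmetric singular integrals on a $3$-regular set in $\mathbb H^1$ forces the weak geometric lemma for vertical $\beta$-numbers. He named boundary value problems and harmonic measure as eventual applications. For regular sets, the singular integral theory is now in place. After work of Hoffman and Jaye [HJ], Cao [C1] proved that the codimension one Riesz transform is bounded exactly when the squared vertical $\beta$-numbers satisfy a Carleson condition. This paper concerns harmonic measure.

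**Problem 1.** *Find necessary and sufficient geometric conditions for harmonic measure to behave, at small scales, like a constant multiple of surface measure.*

In Euclidean space, the answer is the theorem of Kenig and Toro [KT1, KT2, KT3], which builds on [JK, AC]. For a sufficiently Reifenberg flat domain with regular boundary, the logarithm of the Poisson kernel $k$ lies in VMO if and only if the unit normal does. Parabolic versions are due to Hofmann, Lewis and Nyström [HLN] and Engelstein [E].

In Carnot groups, earlier results on rough domains concern doubling, absolute continuity and $L^p$ solvability; see [CG, CGN, OV]. The closest is Cao's theorem [C2] that, among one-sided chord-arc domains in $\mathbb H^n$, $n\ge2$, harmonic measure is an $A_\infty$ weight exactly on the chord-arc ones. We know of no Kenig–Toro theorem in any non-abelian group.

There are two obstacles. First, the Euclidean theory uses that derivatives of harmonic functions are harmonic, through Rellich identities and the subharmonicity of $|\nabla u|$. In $\mathbb H^1$ one has instead $\Delta Xu=-2YTu$. Second, the normal turns out to be the wrong quantity in $\mathbb H^1$.

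Let $\mathbb G$ be a Carnot group of homogeneous dimension $s+1$; notation is collected in Section 1.2. Let $\Omega\subset\mathbb G$ be open and $E=\partial\Omega$. We write $\nabla 1_\Omega=\nu\sigma$, where $\sigma$ is the perimeter measure and $\nu$ is the inner horizontal unit normal. A *height function* $y$ is the signed distance to a vertical hyperplane.

**Definition 1.1** (Flat domains). Let $B_0$ be a ball centred on $E$. The set $\Omega$ is *$(\delta,A)$-flat in $B_0$* if it has locally finite perimeter in $B_0$, and every ball $B=B(x,r)\subset B_0$ with $x\in E$ satisfies:

- $r^s/A\le\sigma(B)\le Ar^s$;
- $B\cap\{y>\delta r\}\subset B\cap\Omega\subset\{y>-\delta r\}$ for some height function $y$ with $y(x)=0$.

Let $u$ be positive and harmonic in $\Omega\cap B_0$, and vanish continuously on $E\cap B_0$. Extend $u$ by zero, and put
$$\omega=\Delta u,\qquad k=d\omega/d\sigma .$$
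If $u$ is a Green function with pole outside $B_0$, then $\omega$ is harmonic measure and $k$ is the Poisson kernel.

Write $\langle f\rangle_F$ for the $\sigma$-average of $f$ over $F$. For balls centred on $E$, define
$$\|f\|_B=\sup_{B'\subset B}\big\langle|f-\langle f\rangle_{B'}|\big\rangle_{B'},\qquad \beta(B(x,r))^2=\inf_y\, r^{-s-2}\int_{B(x,r)}y^2\,d\sigma,$$
$$\mathcal C(B)^2=\sup_{B(x,2r)\subset B}r^{-s}\int_0^r\!\!\int_{B(x,r)}\beta(B(z,t))^2\,d\sigma(z)\,\frac{dt}t .$$
By convention, $\|\log k\|_B=\infty$ unless $\omega$ and $\sigma$ are mutually absolutely continuous in $B$.

**Definition 1.2.** Let $V_1\oplus\dots\oplus V_\iota$ be the stratification of $\mathbb G$. We say that $\mathbb G$ satisfies **(G)** if every hyperplane $V\subset V_1$ generates the Lie algebra $V\oplus V_2\oplus\dots\oplus V_\iota$.

The group $\mathbb H^n$ satisfies (G) exactly when $n\ge2$. Here is the main result.

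**Theorem 1.3.** *For every $\mathbb G$ and $A\geq 1$ there are $\delta,\rho_0,\alpha,C>0$ with the following property. Let $\Omega$ be $(\delta,A)$-flat in $B_0$, and let $u$ be as above. Let $M$ be either $\mathcal C(B_0)$ or $\|\log k\|_{B_0}$. If $\mathbb G$ satisfies (G), one may also take $M=\|\nu\|_{B_0}$. If $M\le\delta$, then*
$$\mathcal C(\rho B_0)+\|\log k\|_{\rho B_0}+\|\nu\|_{\rho B_0}\le C(M+\rho^\alpha),\qquad 0<\rho\le\rho_0 .$$

Applying this in very small and very large balls gives the next statement.

**Corollary 1.4.** *Let $\Omega$ be $(\delta,A)$-flat in $B_0$, and let $x\in E\cap B_0$. Then, as $r\to0$,*
$$\|\log k\|_{B(x,r)}\to0\quad\Longleftrightarrow\quad\mathcal C(B(x,r))\to0\quad\Longrightarrow\quad\|\nu\|_{B(x,r)}\to0 .$$
*Under (G), all three conditions are equivalent.*

*If the hypotheses on $\Omega$ and $u$ hold in every ball, then $\|\log k\|_{\mathrm{BMO}}\sim\mathcal C(\mathbb G)$ as soon as either is at most $\delta$. Under (G), the same holds with $\|\nu\|_{\mathrm{BMO}}$ as a third comparable quantity.*

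For example, intrinsic $C^1$ hypersurfaces are flat in small balls and have continuous normal [FSSC]. So in $\mathbb H^n$, $n\geq2$, their Poisson kernels satisfy $\log k\in\mathrm{VMO}_{loc}$, and hence $k\in L^p_{loc}$ for all $p<\infty$. Condition (G) cannot be dropped from Theorem 1.3:

**Proposition 1.5.** *There are $A,c>0$ such that, for every $\eta>0$, some $\Omega\subset\mathbb H^1$ has the following properties. It is $(\eta,A)$-flat in every ball, $\|\nu\|_{\mathrm{BMO}}\le\eta$, and $\|\log k\|_{\mathrm{BMO}}>c$ for every positive harmonic function in $\Omega$ vanishing on $E$.*

We do not construct a single domain in $\mathbb H^1$ with $\nu\in\mathrm{VMO}$ and $\log k\notin\mathrm{VMO}$. Nor do we treat boundaries without the regularity and initial flatness of Definition 1.1.

### 1.1. An interior square function

The proof passes through the numbers $\gamma\approx\operatorname{dist}(\cdot,E)\,|\nabla^2u|/|\nabla u|$. It follows the chain
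$$(\beta)\ \text{ or }\ (\log k)\ \text{ or }\ (\nu)\quad\Longrightarrow\quad(\gamma)\quad\Longrightarrow\quad(\beta),\ (\log k)\ \text{ and }\ (\nu),$$
where each symbol stands for the smallness of the corresponding norm. For the first implication, a blow-up reduces each hypothesis to a linear Dirichlet or Neumann problem on a half-space.

The hardest case is $(\log k)$, because $\nu$ might oscillate wildly far below the scale of observation. In Euclidean space, the subharmonicity of $|\nabla u|$ is used to exclude this. We replace it by a martingale argument. The Neumann problem shows that the radial increments of the dyadic averages of $\nu$ control the full increments. A convexity inequality shows that the radial increments are only a small part of the full ones. Together, these facts force all the increments to be small.

Several tools are borrowed. Carleson estimates for Green functions via excess decay appear in David, Li and Mayboroda [DLM], and are applied to $\log k$ in [BTZ]. The passage from a Carleson condition to a weight goes back to Fefferman, Kenig and Pipher [FKP]. The summation over boundary layers of cubes is in the spirit of Tolsa [T]. The contrast between $n=1$ and $n\ge2$ for $\beta$-numbers was found by Chousionis, Li and Young [CLY1, CLY2].

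### 1.2. Notation and standard facts

We identify $V_1$ with Euclidean $\mathbb R^m$, $m\geq2$, and write $X_\xi$ for the left-invariant field given by $\xi\in\mathbb R^m$. The symbols $\nabla$, $\nabla^2$ and $\Delta$ denote the horizontal gradient, the unsymmetrised horizontal Hessian and the sub-Laplacian. The space $S^{1,2}$ consists of the $f\in L^2$ with $\nabla f\in L^2$. We use Haar measure $|\cdot|$ and the Carnot–Carathéodory distance $d$.

Let $\pi\colon\mathbb G\to\mathbb R^m$ be the horizontal projection. *Affine* functions are those of the form $\xi\cdot\pi+c$, and height functions are those with $|\xi|=1$. A *test function for* $B=B(x,r)$ is a $1/r$-Lipschitz function compactly supported in $B$ and bounded by $1$.

We freely use the Harnack, Caccioppoli and Poincaré inequalities, and interior estimates for harmonic functions. We also use that a non-negative subharmonic function is bounded on a ball by a constant times its $L^p$ average on the doubled ball, for each $p>0$. See [BLU, CDG, J].

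Implicit constants depend only on $\mathbb G$ and $A$, unless a subscript indicates otherwise. The parameter $\delta$ is chosen last. We write $o(1)$ for a quantity that tends to zero with $\delta$, uniformly in $\Omega$, $u$ and the balls involved.

## 2. Harmonic functions near flat boundaries

### 2.1. Half-spaces

Let $y=e\cdot\pi$ with $|e|=1$, and put $H=\{y>0\}$ and $Y=X_e$. Then $\mathbb W=\partial H$ is a subgroup with Lie algebra $\mathfrak w=e^\perp\oplus V_2\oplus\dots\oplus V_\iota$. Every point is uniquely of the form $w\exp(tY)$ with $w\in\mathbb W$. Moreover $\nabla1_H=e\,\sigma_H$, where $\sigma_H$ is a Haar measure on $\mathbb W$. All constants below are uniform in $e$.

**Lemma 2.1.** *Let $B=B(0,1)$, and let $v\in S^{1,2}(H\cap B)$ be harmonic. Assume one of the following:*

- **(D)** $v1_H\in S^{1,2}(B)$;
- **(N)** $\int_H\nabla v\cdot\nabla\phi=0$ *for all* $\phi\in C_c^\infty(B)$.

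*Then, for some $c=c(\mathbb G)>0$, the function $v$ is smooth up to the boundary in $cB$, and $\sup_{H\cap cB}|\nabla^2v|\lesssim\|v\|_{L^2(H\cap B)}$.*

*Proof.* This is an instance of the regularity theory of Kohn and Nirenberg [KN]; we give a direct argument. The ball is shrunk finitely many times without comment. Left translation along $Y$, followed by mollification, shows that $\eta^2v$ is a legitimate test function in both cases, for any cutoff $\eta$. So the Caccioppoli inequality holds up to the boundary.

Let $g=\exp(tZ)$ with $Z\in\mathfrak w$, $|Z|\le1$ and $t$ small. On bounded sets, $d(p,gp)\le h:=C|t|^{1/\iota^2}$. Put $p'=p\exp(10hY)$. Estimate $v(p)-v(p')$ and $v(gp)-v(gp')$ by integrating $Yv$. By interior estimates and the Poincaré inequality, $|v(p')-v(gp')|$ is at most $Ch$ times the $L^2$ average of $\nabla v$ on $B(p',5h)\subset H$. Integrating in $p$ gives
$$\|v(g\,\cdot)-v\|_{L^2}\lesssim h\|\nabla v\|_{L^2}\lesssim h\|v\|_{L^2}.$$

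The difference $v(g\,\cdot)-v$ solves the same boundary value problem. Iterating, differences of sufficiently high order along $\exp(tZ)$ are $O(t^2)\|v\|_{L^2}$. By Marchaud's inequality, the right-invariant derivative of $v$ along $Z$ lies in $L^2$. It again solves the same problem, so the argument can be repeated.

Thus, in the coordinates $w\exp(tY)$, all $w$-derivatives of $v$ and of $\partial_tv$ lie in $L^2$. The equation expresses $\partial_t^2v$ through $w$-derivatives, with polynomial coefficients. So derivatives of all orders lie in $L^2$, and the Sobolev embedding finishes the proof. ∎

**Lemma 2.2.** *Let $v\in S^{1,2}_{loc}(\mathbb G)$ be positive and harmonic in $H$, and zero outside $H$. If $\sup_{B(0,R)}v\lesssim v(\exp RY)$ for all $R\ge1$, then $v=\theta y^+$ for some $\theta>0$.*

*Proof.* Take a smooth bounded $\chi\ge0$ which vanishes on $B(0,\frac12)$ and equals $1$ outside $B(0,1)$. For large $K$, the function $b=y+Ky^2-\chi$ is subharmonic. Fix $\eta<\frac12$ with $\eta+K\eta^2\le1$.

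On the boundary of $B(0,1)\cap\{0<y<\eta\}$ we have $b\le0$, except where $y=\eta$. There $b\le1$, and $v\gtrsim v(\exp Y)$ by Harnack's inequality. The maximum principle gives $v(\exp tY)\gtrsim t\,v(\exp Y)$ for $0<t<\eta$.

Applied to dilates of $v$, this yields $v(\exp RY)\lesssim R\,v(\exp Y)$ for large $R$. Lemma 2.1 at scale $R\to\infty$ now gives $\nabla^2v=0$ in $H$. So $v$ is affine in $H$ and vanishes on $\mathbb W$. ∎

### 2.2. Flat domains

From now on $\Omega$, $u$ and $B_0$ are as in Theorem 1.3. Unless stated otherwise, the balls about which we make assertions are centred on $E$, and they and their fixed multiples lie in $\delta B_0$. The extended function $u$ is subharmonic, and belongs to $S^{1,2}_{loc}(B_0)$ by the Caccioppoli inequality for $(u-t)^+$, $t\downarrow0$.

For $B=B(x,r)$ put
$$V(B)=\{p\in\Omega\cap10B:d(p,E)\ge r/10\},\qquad W(B)=\{p\in\Omega\cap C_0B:d(p,E)>r/C_0\}.$$
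If $C_0=C_0(\mathbb G)$ is large and $\delta$ is small, any two points of $V(B)$ are joined inside $W(B)$ by a horizontal curve of length at most $C_0r$. Indeed, flatness in $2C_0B$ reduces this to the same property of a half-space.

**Lemma 2.3.** *Fix $\Lambda\ge1$. For each $B=B(x,r)$ there are $\theta>0$ and a height function $y$, with $y(x)=0$, such that in $\Lambda B$*
$$\Omega\,\triangle\,\{y>0\}\subset\{|y|\le o(1)r\}\qquad\text{and}\qquad|u-\theta y^+|\le o(1)\theta r .$$

*Proof.* Consider a sequence with $\delta_i\to0$, normalised so that $B=B(0,1)$. Flatness in $B(0,\delta_i^{-1/2})$ gives height functions $y_i$ satisfying the first assertion, and we may assume $y_i\to y$. Normalise $u_i(\exp Y_i)=1$.

Fix $R\geq 1$, and let $i$ be large. Harnack chains through the regions $W$ give an exponent $a=a(\mathbb G)$ with
$$u_i(p)\lesssim\big(R/d(p,E_i)\big)^a\,u_i(\exp RY_i),\qquad p\in\Omega_i\cap B(0,2R).$$
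By regularity, the points of $B(0,2R)$ within $t$ of $E_i$ have measure $\lesssim tR^s$. The bound for subharmonic functions with exponent $1/(2a)$ therefore gives $\sup_{B(0,R)}u_i\lesssim u_i(\exp RY_i)\lesssim_R1$.

A subsequence converges weakly in $S^{1,2}_{loc}$, and locally uniformly off $\{y=0\}$. By Lemma 2.2, the limit is $y^+$. The convergence is also locally uniform near $\{y=0\}$, because each $u_i$ is bounded by a constant times its local averages. This compactness statement proves the lemma. ∎

Define
$$\gamma(B)=\sup_{W(B)}\frac{r|\nabla^2u|}{|\nabla u|},\qquad\Gamma(B)=\sup_{B'\subset B}\gamma(B').$$
Let $p_B$ be the first point of a fixed dense sequence with $p_B\in\Omega\cap B$ and $d(p_B,E)>r/2$. Let $\ell_p=u(p)+\nabla u(p)\cdot(\pi-\pi(p))$, and put
$$\theta_B=|\nabla u(p_B)|,\qquad e_B=\nabla u(p_B)/\theta_B,\qquad y_B=\ell_{p_B}/\theta_B,\qquad H_B=\{y_B>0\}.$$

Lemma 2.3 and interior estimates give $\gamma(B)=o(1)$. They also show that the conclusions of Lemma 2.3, apart from $y(x)=0$, hold with $\theta_B$ and $y_B$. Integrating $\nabla^2u$ along the connecting curves, we obtain
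$$|\nabla u(p)-\nabla u(p')|+r^{-1}\sup_{10B}|\ell_p-\ell_{p'}|\lesssim\gamma(B)|\nabla u(p)|,\qquad p,p'\in V(B).\tag{2.4}$$

## 3. The numbers $\gamma$ and the boundary

We use Christ's dyadic cubes [Ch], constructed on a regular subset of $E$ which contains $E\cap\frac14B_0$. These are nested Borel partitions $\mathcal D_j$. Each $Q\in\mathcal D_j$ has diameter at most $2^{-j}/100$ and contains $E\cap B(x_Q,c2^{-j})$. For some $\kappa\in(0,1]$,
$$\sigma\big(\{z:\ d(z,Q)\le t2^{-j},\ d(z,E\setminus Q)\le t2^{-j}\}\big)\lesssim t^\kappa\sigma(Q),\qquad0<t\le100.\tag{3.1}$$

Put $\tau=\kappa/2$ and $B_j(x)=B(x,2^{-j})$. The *excess* of $B=B(x,r)$ is defined by
$$\varepsilon(B)^2=\sum_{i\ge0}2^{-\tau i}\,r^{-s}\int_{10B}\gamma(B(z,2^{-i}r))^2\,d\sigma(z).$$
Clearly $\varepsilon(B)\lesssim\Gamma(11B)=o(1)$.

### 3.1. The excess controls the boundary

In this subsection $B=B(x,r)$, and we drop the subscript from $\theta_B,e_B,y_B,H_B$.

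**Lemma 3.2.** *We have*
$$r^{-s-2}\int_{2B}y^2\,d\sigma+\theta^{-2}r^{-s-1}\int_{\Omega\cap B}\big(|\nabla u-\theta e|^2+r^{-2}|u-\theta y|^2\big)\lesssim\varepsilon(B)^2 .$$

*Proof.* For $z\in E\cap9B$, write $\gamma^l(z)=\gamma(B(z,2^{-l}r))$ and $G_i(z)=\sum_{l\le i}\gamma^l(z)$. By Cauchy–Schwarz,
$$\int_{9B}G_i^2\,d\sigma\lesssim2^{\tau i}\varepsilon(B)^2r^s.\tag{3.3}$$

Let $p\in V(B(z,2^{-i}r))$. Apply (2.4) to consecutive points of the list $p_B,\ p_{B(z,r/2)},\dots,\ p_{B(z,2^{-i}r)},\ p$. Since $\gamma=o(1)$, the length of the gradient changes by a factor $1+o(1)$ at each step. Hence
$$|\nabla u(p)|\lesssim2^{\tau i/10}\theta,\qquad|\nabla u(p)-\theta e|\lesssim2^{\tau i/10}\theta\,G_i(z),\tag{3.4}$$
and
$$|\ell_p-\theta y|\lesssim\theta r\sum_{l\le i}2^{-l/2}\gamma^l(z)\quad\text{on }B(z,10\cdot2^{-i}r).$$
Evaluate the last estimate at $z$ and let $i\to\infty$. Then $\ell_p(z)\to0$, and Cauchy–Schwarz bounds the first integral in the lemma.

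Next let $p\in\Omega\cap B$ with $2^{-i}r\le d(p,E)<2^{1-i}r$. The estimates above apply for every $z\in E\cap B(p,2^{2-i}r)$. Square them, average in $z$, and integrate over all such $p$. By (3.3), this layer contributes $\lesssim2^{-i}2^{6\tau i/5}\varepsilon(B)^2$ to the second term. Sum over $i$. ∎

In particular, $\beta(B)\lesssim\varepsilon(B)$.

Now let $y'$ be any height function such that $\Omega\triangle\{y'>0\}\subset\{|y'|\le o(1)r\}$ in $2B$. Write $H'=\{y'>0\}$, $e'=\nabla y'$ and $Y'=X_{e'}$. We claim that
$$|(\Omega\triangle H')\cap B|\lesssim\int_{2B}|y'|\,d\sigma.\tag{3.5}$$
Take a smooth $\phi\colon\mathbb G\to[0,1]$ supported in $2B$, with $\phi=1$ on $B\cap\{|y'|\le r/100\}$ and $Y'\phi=0$ on $\{|y'|\le r/100\}$. The divergence theorem gives
$$\int\phi\,|1_\Omega-1_{H'}|=-\int Y'(|y'|\phi)\,(1_\Omega-1_{H'})=\int|y'|\phi\;e'\cdot\nu\,d\sigma,$$
which proves (3.5).

Let $\phi$ be a test function for $B$. By (3.5) and Lemma 3.2,
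$$\int\phi\,\nu\,d\sigma-e\int\phi\,d\sigma_H=-\int(1_\Omega-1_H)\nabla\phi=O(\varepsilon(B)r^s),\tag{3.6}$$
$$\int\phi\,d\omega-\theta\int\phi\;e\cdot\nu\,d\sigma=-\int_\Omega(\nabla u-\theta e)\cdot\nabla\phi=O(\theta\,\varepsilon(B)r^s).\tag{3.7}$$
It follows that $\omega(B)\sim\theta r^s$, and that
$$\Big|\int\phi\,\nu\,d\sigma-\frac e\theta\int\phi\,d\omega\Big|\lesssim\varepsilon(B)r^s.\tag{3.8}$$

For a cube $P$, put $\nu_P=\langle\nu\rangle_P$ and $k_P=\omega(P)/\sigma(P)$.

**Lemma 3.9.** *Let $B=B_j(x)$, and let $P\in\mathcal D_j\cup\mathcal D_{j+1}$ with $P\subset\frac12B$. Then $k_P\sim\theta$ and*
$$\Big|\nu_P-\frac{k_P}\theta\,e\Big|\lesssim\varepsilon(B).$$
*In particular, $|\nu_P|\sim1$.*

*Proof.* The first claim follows from the estimate $\omega(B')\sim\theta_{B'}r(B')^s$, applied to $B$ and to the inner ball of $P$.

Let $f_i=\min\{1,2^ir^{-1}d(\cdot,E\setminus P)\}$. On $E$, the function $f_0$ agrees with a bounded multiple of a test function for $B$, so (3.8) applies to it. For $i\ge1$, the restriction of $f_i-f_{i-1}$ to $E$ lives in a boundary layer of $P$ of width $2^{1-i}r$. A partition of unity writes it as a sum of bounded multiples of test functions for balls $B'$ of radius $r'=2^{-i}r$, with bounded overlap. By (3.1),
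$$\sum_{B'}(r')^s\lesssim2^{-\kappa i}r^s .$$
With (3.4), this gives $\sum_{B'}\omega(B')\to0$ as $i\to\infty$. So $f_i\to1_P$ in $L^1(\sigma+\omega)$.

For $z\in E\cap B'$, (3.4) also gives
$$\theta_{B'}\Big|\frac{e_{B'}}{\theta_{B'}}-\frac e\theta\Big|=\frac{|\theta_{B'}e_{B'}-\theta e|}\theta\lesssim2^{\tau i/10}G_i(z).$$
Moreover, $\sum_{B'}\varepsilon(B')^2(r')^s\lesssim2^{\tau i}\varepsilon(B)^2r^s$ by the definition of the excess. Apply (3.8) in each $B'$, and use Cauchy–Schwarz and (3.3):
$$\Big|\int(f_i-f_{i-1})\Big(\nu\,d\sigma-\frac e\theta\,d\omega\Big)\Big|\lesssim2^{-\kappa i/2}\,2^{3\tau i/5}\,\varepsilon(B)r^s .$$
Since $\tau=\kappa/2$, this is summable in $i$. ∎

### 3.2. The boundary controls $\gamma$

For a scalar or vector function $f$, let $q[f](B)$ be the supremum of $r^{-s}|\int\phi f\,d\sigma|$ over test functions $\phi$ for $B$ with $\int\phi\,d\sigma=0$. According to the choice of $M$ in Theorem 1.3, define
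$$q(B)=\begin{cases}\beta(B),&M=\mathcal C(B_0),\\ q[k/\theta_B](B)+q[e_B\cdot\nu](B),&M=\|\log k\|_{B_0},\\ q[\nu](B),&M=\|\nu\|_{B_0}\text{ and (G) holds.}\end{cases}$$

**Proposition 3.10.** *There is $C_*=C_*(\mathbb G,A)$ with the following property. For every sufficiently large integer $N$ there is $C_N$ such that, for sufficiently small $\delta$,*
$$\gamma(2^{-N}B)\le C_*2^{-N}\varepsilon(B)+C_N\,q(B).$$

*Proof.* Fix $N$, and suppose that the inequality fails along a sequence with $\delta_i\to0$ and $C_N=i$. Normalise $B=B(0,1)$ and $\theta_B=1$, and write $y_i,e_i,H_i,\varepsilon_i,q_i$ for the associated objects. Lemma 3.2 and interior estimates give $\gamma(2^{-N}B)\lesssim_N\varepsilon_i$. Therefore $\varepsilon_i>0$ and $q_i/\varepsilon_i\to0$. Also $\varepsilon_i\to0$. Put
$$v_i=(u_i-y_i)/\varepsilon_i\quad\text{on }\Omega_i,\qquad h_i=(1_{\Omega_i}-1_{H_i})/\varepsilon_i .$$

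By Lemma 3.2 and (3.5), we may pass to a subsequence such that:

- $y_i\to y=e\cdot\pi$, and we put $H=\{y>0\}$;
- $v_i\to v$ smoothly on compact subsets of $H\cap B$, where $v$ is harmonic and $\|v\|_{S^{1,2}(H\cap B)}\lesssim1$;
- $v_i1_{\Omega_i}\to v1_H$ and $(\nabla v_i)1_{\Omega_i}\to(\nabla v)1_H$ weakly in $L^2(B)$;
- $h_i$ converges weakly in $B$ to a signed measure $h$ on $\partial H$, of total variation $\lesssim1$.

The function $(u_i-y_i^+)/\varepsilon_i$ equals $v_i1_{\Omega_i}+y_ih_i$, and its gradient is $(\nabla v_i)1_{\Omega_i}+e_ih_i$. Since $y_ih_i\to0$ in $L^1(B)$, we obtain
$$\nabla(v1_H)=(\nabla v)1_H+e\,h.\tag{3.11}$$

We claim that $v-a$ satisfies (D) or (N) in $\frac12B$, for an affine function $a$ with coefficients $\lesssim1$. Given this, Lemma 2.1 yields $|\nabla^2v|\lesssim1$ in $H\cap B(0,c/2)$. Since $|\nabla u_i|\to1$ on $W(2^{-N}B)$, we get $\limsup_i\gamma(2^{-N}B)/\varepsilon_i\lesssim2^{-N}$. The constant is independent of $N$, so this is a contradiction for large $C_*$. It remains to prove the claim.

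*The case of $\beta$.* Choose height functions $y_i'$, with gradients $e_i'$, such that $\|y_i'\|_{L^2(\sigma_i|_B)}/\varepsilon_i\to0$. The affine function $y_i'-(e_i'\cdot e_i)y_i$ has gradient orthogonal to $e_i$, and $L^2(\sigma_i|_B)$ norm $\lesssim\varepsilon_i$. By flatness and regularity, its coefficients are $\lesssim\varepsilon_i$. Changing the sign of $y_i'$ if necessary, we may assume that $(y_i'-y_i)/\varepsilon_i$ converges to an affine function $a$ with bounded coefficients.

By (3.5), $(1_{\Omega_i}-1_{\{y_i'>0\}})/\varepsilon_i\to0$ in $L^1(\frac12B)$. Repeating the derivation of (3.11) with $y_i'$ in place of $y_i$ gives
$$\nabla((v-a)1_H)=(\nabla(v-a))1_H\quad\text{in }\tfrac12B.$$
This is (D).

For the other two cases, fix a non-negative $\eta\in C_c^\infty(B)$ equal to $1$ on $\frac12B$. For $\phi\in C_c^\infty(B)$, put $c_i(\phi)=\int\phi\,d\sigma_i/\int\eta\,d\sigma_i$. Then, for any $f$,
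$$\int\phi f\,d\sigma_i=c_i(\phi)\int\eta f\,d\sigma_i+O_\phi\big(q[f](B)\big).\tag{3.12}$$
In both cases $q[e_i\cdot\nu_i](B)\to0$. So (3.12) and (3.6) show that $c_i(\phi)\to\int\phi\,d\sigma_H/\int\eta\,d\sigma_H$.

*The case of $\log k$.* Apply (3.12) to $f=k_i-e_i\cdot\nu_i$, divide by $\varepsilon_i$, and use the identity in (3.7). In the limit,
$$\int_H\nabla v\cdot\nabla\phi=-b\int\phi\,d\sigma_H,\qquad\phi\in C_c^\infty(B),$$
for a constant $|b|\lesssim1$. Thus $v-by$ satisfies (N).

*The case of $\nu$.* Let $\xi\perp e$, and choose $\xi_i\perp e_i$ with $\xi_i\to\xi$. Apply (3.12) to $f=\xi_i\cdot\nu_i$, divide by $\varepsilon_i$, and use the identity in (3.6). This gives $X_\xi h=(b\cdot\xi)\sigma_H$, where $b\in e^\perp$ is independent of $\xi$ and $|b|\lesssim1$.

So $h-(b\cdot\pi)\sigma_H$ is annihilated by $X_\xi$ for all $\xi\in e^\perp$. By (G), it is annihilated by every left-invariant field on the group $\partial H$. The set $\partial H\cap B$ is connected, being star-shaped under dilations. Hence $h=a\sigma_H$ for an affine $a$ with bounded coefficients. By (3.11), $v-a$ satisfies (D). ∎

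## 4. Carleson estimates and the proof of the main theorem

### 4.1. Steps of the proof

Assume $M\le\delta$. We first sum Proposition 3.10 over dyadic scales. This bounds the Carleson norm of the excess by $M+\Gamma$ (Proposition 4.4). Lemma 3.9 then bounds all three boundary norms by $M+\Gamma$ (Proposition 4.9). A last application of Proposition 3.10 bounds $\Gamma$ itself.

Write $f_j$ for the conditional expectation of $f$ with respect to $\mathcal D_j$ and $\sigma$, and put $D_jf=f_{j+1}-f_j$. Let $k_j=k_P$ on $P\in\mathcal D_j$; this makes sense before we know that $\omega\ll\sigma$. Put
$$b_j=k_{j+1}/k_j-1,\qquad\hat\nu_j=\nu_j/|\nu_j|.$$
We let $\gamma_j(x)$, $\varepsilon_j(x)$ and $q_j(x)$ denote the values of $\gamma$, $\varepsilon$ and $q$ on $B_j(x)$. Lemma 3.9 gives $1+b_j\sim1$, $|\nu_j|\sim1$, and
$$|\hat\nu_{j+1}-\hat\nu_j|\lesssim\varepsilon_j,\qquad|D_j\nu|\lesssim|b_j|+\varepsilon_j,\qquad|b_j|\lesssim|D_j\nu|+\varepsilon_j.\tag{4.1}$$

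### 4.2. Two summation lemmas

Fix $Q_0\in\mathcal D_{j_0}$, and put $\Gamma_0=\Gamma(100B_{j_0}(x_{Q_0}))$. A *slow weight* is a sequence of functions $w_j$ on $Q_0$, $j\ge j_0$, with the following properties. Each $w_j$ is constant on the cubes of $\mathcal D_j$, satisfies $1\le w_j\le\bar w$, and
$$w_j(x)\le2\cdot2^{\tau|j-l|/4}\,w_l(z)\qquad\text{whenever }d(x,z)\le10\cdot2^{-j}.$$
For a sequence of functions $g=(g_j)$, put
$$[g]_w^2=\sum_{j\ge j_0}\big\langle w_j|g_j|^2\big\rangle_{Q_0}.$$
We omit the subscript when $w\equiv1$. The implicit constants in the next two lemmas do not depend on $\bar w$.

**Lemma 4.2.** *We have $[\varepsilon]_w^2\lesssim[q]_w^2+\bar w\,\Gamma_0^2$.*

*Proof.* Let $[\cdot]_J$ be the norm $[\cdot]_w$ with the sum restricted to $j\le J$. We first show that
$$[\varepsilon]_J^2\lesssim[\gamma]_J^2+\bar w\,\Gamma_0^2 .$$
By (3.1), the pairs $(x,j)$ with $E\cap10B_j(x)\not\subset Q_0$ contribute $\lesssim\bar w\Gamma_0^2$. For the other pairs, insert the definition of $\varepsilon_j(x)$. The terms involving $\gamma_{j+i}$ with $j+i>J$ contribute $\lesssim\bar w\Gamma_0^2$, because of the factor $2^{-\tau i}$. By Fubini's theorem and slow variation, the rest is $\lesssim\sum_i2^{-3\tau i/4}[\gamma]_J^2$.

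Proposition 3.10 reads $\gamma_{j+N}\le C_*2^{-N}\varepsilon_j+C_Nq_j$. Therefore
$$[\gamma]_J^2\le C2^{-N}[\varepsilon]_J^2+C_N'\big([q]_w^2+\bar w\,\Gamma_0^2\big).$$
Fix $N=N(\mathbb G,A)$ large, absorb the finite quantity $[\varepsilon]_J^2$, and let $J\to\infty$. ∎

**Lemma 4.3.** *Suppose that a function $f^B\in L^2_{loc}(\sigma)$ is given for each $B=B_j(x)$ with $x\in Q_0$ and $j\ge j_0$. Put $\tilde q_j(x)=q[f^B](B)$, and assume $\tilde q_j\le S$. Assume also that*
$$|D_lf^B|\lesssim2^{\tau|j-l|/8}g_l\quad\text{on }Q_0\cap2B,\qquad l\ge j_0,$$
*where $g_l$ is constant on the cubes of $\mathcal D_{l+1}$. Then $[\tilde q]_w^2\lesssim[g]_w^2+\bar wS^2$.*

*Proof.* By (3.1), the balls with $E\cap2B\not\subset Q_0$ contribute $\lesssim\bar wS^2$. For any other ball and any mean zero test function $\phi$, expand
$$\int\phi f^B\,d\sigma=\sum_{l\ge j_0}\int\phi\,D_lf^B\,d\sigma .$$
For $l\ge j$, the cancellation of $D_lf^B$ bounds the $l$-th term by $C2^{j-l}\int_{2B}|D_lf^B|\,d\sigma$. For $l<j$, the term vanishes unless $B$ meets two cubes of $\mathcal D_{l+1}$. In that case $E\cap B$ lies in the set $F_{j,l}$ of points within $2^{1-j}$ of the complement in $E$ of their own $\mathcal D_{l+1}$-cube.

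Put $m_{j,l}=2^{j-l}$ for $l\ge j$, and $m_{j,l}=2^{\kappa(j-l)/2}1_{F_{j,l}}$ for $l<j$. Cauchy–Schwarz gives
$$\tilde q_j(x)^2\lesssim\sum_{l\geq j_0}\big\langle m_{j,l}\,|D_lf^B|^2\big\rangle_{2B}.$$
By (3.1), the average of $m_{j,l}$ over any cube of $\mathcal D_{l+1}$ is $\lesssim2^{-\kappa|j-l|/2}$. Multiply by $w_j(x)$ and integrate over the centres $x$ under consideration. The result is
$$\lesssim\sum_l2^{(\tau-\kappa)|j-l|/2}\int_{Q_0}w_lg_l^2\,d\sigma .$$
Now sum over $j$. ∎

### 4.3. From the boundary to the excess

**Proposition 4.4.** *For each choice of $M$, we have $[\varepsilon]\lesssim M+\Gamma_0$.*

*Proof.* If $M=\mathcal C(B_0)$, then $[q]\lesssim M$, and Lemma 4.2 applies.

If $M=\|\nu\|_{B_0}$, then $q_j\lesssim M$. Also $[D\nu]^2=\langle|\nu-\nu_{Q_0}|^2\rangle_{Q_0}\lesssim M^2$ by the John–Nirenberg inequality. Apply Lemmas 4.3 and 4.2.

Now let $M=\|\log k\|_{B_0}\le\delta$. The John–Nirenberg inequality gives
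$$q[k/\theta_B](B)\lesssim M,\qquad\log\langle k\rangle_{Q_0}-\langle\log k\rangle_{Q_0}\lesssim M^2 .$$
By (3.7), it follows that $q_j\lesssim M+\Gamma_0$. Since the $b_j$ are martingale differences, Jensen's inequality gives
$$[b]^2\lesssim\sum_{j\geq j_0}\big\langle b_j-\log(1+b_j)\big\rangle_{Q_0}\le\log\langle k\rangle_{Q_0}-\langle\log k\rangle_{Q_0}\lesssim M^2.\tag{4.5}$$

If $d(x,z)\le10\cdot2^{-j}$ and $|j-l|\le1$, then
$$k_j(x)/k_l(z)=1+o(1),\qquad|\nu_j(x)-\nu_l(z)|=o(1).\tag{4.6}$$
The first relation follows from the John–Nirenberg inequality. The second follows from the first, together with Lemmas 2.3 and 3.9.

Let $\lambda\ge1$ be a large constant, to be fixed before $\delta$, and put
$$w_j=|\nu_j|^{-\lambda},\qquad\varrho_j=\hat\nu_j\cdot D_j\nu .$$
Thus $\varrho_j$ is the radial part of the increment. Since $|\nu_j|\sim1$, (4.6) shows that $w$ is a slow weight for small $\delta$, with $\bar w\lesssim_\lambda1$. Note that $[D\nu]_w^2\le\bar w<\infty$. We prove two inequalities whose implicit constants are independent of $\lambda$.

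*The radial increments control the excess.* Let $B=B_j(x)$. By (4.6) and Lemma 3.9, on $Q_0\cap2B$ we have
$$k_l/\theta_B\lesssim(1+o(1))^{|j-l|},\qquad|e_B-\hat\nu_l|\le o(1)(1+|j-l|).$$
So Lemma 4.3 applies to $f^B=k/\theta_B$ with $g_l=|b_l|$. It also applies to $f^B=e_B\cdot\nu$ with $g_l=|\varrho_l|+o(1)|D_l\nu|$. Combining this with Lemma 4.2, (4.1) and (4.5), we get
$$[D\nu]_w^2+[\varepsilon]_w^2\lesssim[\varrho]_w^2+o(1)[D\nu]_w^2+\bar w\,(M+\Gamma_0)^2.\tag{4.7}$$

*The radial increments are small.* Let $\Phi(\xi)=|\xi|^{-\lambda}$ on $\mathbb R^m\setminus\{0\}$. Its Hessian at $\xi$, evaluated on a vector $\zeta$, is
$$\lambda|\xi|^{-\lambda-2}\Big((\lambda+2)\big(\tfrac{\xi}{|\xi|}\cdot\zeta\big)^2-|\zeta|^2\Big).$$
We have $|D_j\nu|=o(1)$ and $c\le|\nu_j|\le1$. So, for $\delta$ small depending on $\lambda$, Taylor's formula gives
$$\Phi(\nu_{j+1})-\Phi(\nu_j)\ge\nabla\Phi(\nu_j)\cdot D_j\nu+\frac\lambda2\,w_j\big(\lambda\varrho_j^2-C|D_j\nu|^2\big),$$
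with $C$ independent of $\lambda$.

Average over $Q_0$ and sum in $j$. The linear terms have mean zero. Moreover $\Phi(\nu_j)\to\Phi(\nu)=1$ boundedly almost everywhere, while $\Phi(\nu_{Q_0})\ge1$. So the left side sums to a non-positive number, and
$$[\varrho]_w^2\le\frac C\lambda\,[D\nu]_w^2.\tag{4.8}$$

Insert (4.8) in (4.7). Choose $\lambda=\lambda(\mathbb G,A)$ large and then $\delta$ small, so that both multiples of $[D\nu]_w^2$ can be absorbed. This gives $[\varepsilon]\le[\varepsilon]_w\lesssim M+\Gamma_0$. ∎

### 4.4. From the excess to the boundary

**Proposition 4.9.** *There is $\Lambda=\Lambda(\mathbb G,A)$ such that*
$$\mathcal C(B)+\|\nu\|_B+\|\log k\|_B+\big\langle|\nu-e_B|^2\big\rangle_B^{1/2}\lesssim M+\Gamma(\Lambda B).$$

*Proof.* Put $T=M+\Gamma(\Lambda B)$, so that $T=o(1)$. For large $\Lambda$, Proposition 4.4 gives $[\varepsilon]\lesssim T$ on all the cubes $Q_0$ used below. Also $\varepsilon_j\lesssim T$ on them. Since $\beta\lesssim\varepsilon$, we get $\mathcal C(B)\lesssim T$.

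For $P\in\mathcal D_j$,
$$\big\langle|\nu_{j+1}|-|\nu_j|\big\rangle_P=\big\langle|\nu_{j+1}|-\nu_{j+1}\cdot\hat\nu_j\big\rangle_P\le\tfrac12\big\langle|\hat\nu_{j+1}-\hat\nu_j|^2\big\rangle_P .$$
Sum this over the subcubes of $Q_0$, using (4.1) and $|\nu_j|\to1$. We find $1-|\nu_{Q_0}|\lesssim T^2$, and hence
$$[D\nu]^2=\big\langle|\nu-\nu_{Q_0}|^2\big\rangle_{Q_0}=1-|\nu_{Q_0}|^2\lesssim T^2.\tag{4.10}$$

By (4.1), also $[b]\lesssim T$. Now
$$\log k_J-\log k_{Q_0}=\sum_{j_0\le j<J}\big(b_j+O(b_j^2)\big),$$
and the $b_j$ are orthogonal on $Q_0$. Therefore
$$\big\langle|\log k_J-\log k_{Q_0}|\big\rangle_{Q_0}\lesssim T,\tag{4.11}$$
uniformly in $J$ and $Q_0$. As $T$ is small, the dyadic John–Nirenberg inequality bounds $k_J$ in $L^2(\sigma|_{Q_0})$, uniformly in $J$. Thus $\omega=k\sigma$ on $Q_0$. By Fatou's lemma, (4.11) holds with $k$ in place of $k_J$; in particular $k>0$ almost everywhere.

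Finally, let $B'=B(z,t)\subset B$, and choose $j$ with $4t\le2^{-j}<8t$. The set $E\cap B'$ is covered by boundedly many cubes $P\in\mathcal D_j$, all inside $\frac12B_j(z)$. Lemma 3.9, (2.4) and $|\nu_P|=1-O(T^2)$ give
$$\nu_P=e_{B'}+O(T),\qquad k_P=\theta_{B'}(1+O(T)).$$
Together with (4.10) and (4.11), these prove the remaining estimates. ∎

*Proof of Theorem 1.3.* We claim that, for each choice of $M$,
$$q(B)\lesssim M+\Gamma(\Lambda B)^2 .$$
For $M=\mathcal C(B_0)$ and $M=\|\nu\|_{B_0}$, we simply have $q(B)\lesssim M$. For $M=\|\log k\|_{B_0}$, we know that $q[k/\theta_B](B)\lesssim M$. Since $1-e_B\cdot\nu=\frac12|\nu-e_B|^2$, Proposition 4.9 gives
$$q[e_B\cdot\nu](B)\lesssim\big\langle|\nu-e_B|^2\big\rangle_B\lesssim\big(M+\Gamma(\Lambda B)\big)^2 .$$
This proves the claim.

Apply Proposition 3.10 to $2^NB'$ for each $B'\subset B$, and recall that $\varepsilon\lesssim\Gamma=o(1)$. For some $\Lambda_1$ depending on $N$,
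$$\Gamma(B)\le\big(C2^{-N}+o(1)\big)\Gamma(\Lambda_1B)+C_N'M .$$
Choose $N$ large and then $\delta$ small, so that the first coefficient is at most $\frac12$. Now $\delta$ is fixed. Iterating over concentric balls gives
$$\Gamma(\rho B_0)\lesssim M+\rho^\alpha,\qquad\alpha=\frac{\log2}{\log\Lambda_1},$$
for all $\rho$ below a constant depending only on $\mathbb G$ and $A$. Proposition 4.9 completes the proof. ∎

*Proof of Corollary 1.4.* For the first part, apply Theorem 1.3 in $B(x,r)$, let $\rho\to0$, and then let $r\to0$. For the second, fix $B$ and apply the theorem with $B_0=\rho^{-1}B$, letting $\rho\to0$. ∎

*Proof of Proposition 1.5.* Write points of $\mathbb H^1$ as $(x,y,t)$, with $t$ the vertical coordinate. By [CLY2, Theorem 1.2], there are $L<\infty$ and a sequence of intrinsic $L$-Lipschitz graphs over $\{y=0\}$ whose Carleson norms $\mathcal C(\mathbb H^1)$ tend to infinity.

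Fix a small $a>0$, and apply the automorphism $(x,y,t)\mapsto(x,ay,at)$. It is bi-Lipschitz and maps vertical planes to vertical planes, so the Carleson norms still tend to infinity. The cone condition shows that the new graphs are intrinsic $O_L(\sqrt a)$-Lipschitz.

By standard properties of such graphs [FS], their epigraphs are $(O_L(\sqrt a),A)$-flat in every ball, with $A$ absolute. Their normals satisfy $|\nu-(0,1)|\lesssim_L\sqrt a$. Choose $a$ so that the flatness constant and $\|\nu\|_{\mathrm{BMO}}$ are at most $\min\{\eta,\delta\}$, where $\delta$ comes from Theorem 1.3.

If $\|\log k\|_{\mathrm{BMO}}\le\delta$, then $\mathcal C(\mathbb H^1)\le C\delta$ by Corollary 1.4. This fails for all graphs far enough along the sequence. So the proposition holds with $c=\delta$. ∎
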